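# $\aleph_1$-Complete Souslin Trees on $\aleph_2$ and Indescribable Cardinals

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

We prove that if $2^{\aleph_0}=\aleph_1$, $2^{\aleph_1}=\aleph_2$ and there is no $\aleph_1$-complete Souslin tree on $\aleph_2$, then $\aleph_2$ is $\Pi^1_n$-indescribable in $L$ for every $n$. Thus $GCH+SH(\aleph_2)$ has strictly greater consistency strength than a weakly compact cardinal. We also prove that every $\kappa$-c.c. forcing which turns an inaccessible $\kappa$ into $\aleph_2$ and forces $GCH$ adds such a tree.

**Introduction** Let $SH(\aleph_2)$ say that there is no $\aleph_2$-Souslin tree. The strength of $GCH+SH(\aleph_2)$ has been studied since Gregory [G] built a Souslin tree from $GCH$ and a non reflecting stationary set of $\omega$-cofinal ordinals. His theorem gives a Mahlo cardinal as a lower bound. Laver and Shelah [LvSh] obtained $CH+SH(\aleph_2)$ from a weakly compact cardinal, in a model where $2^{\aleph_1}>\aleph_2$. Kojman and Shelah [KjSh] made Gregory's tree $\aleph_1$-complete and proposed a way of raising the lower bound to a weakly compact cardinal. Rinot [R1] reached that bound by another route: $GCH+\square(\aleph_2)$ yields an $\aleph_1$-complete Souslin tree, and $\square(\aleph_2)$ holds unless $\aleph_2$ is weakly compact in $L$ ([T]). A common generalization of the theorems of Gregory and Rinot appears in [R2]. To our knowledge, no better lower bound has been known.

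We show that a weakly compact cardinal does not suffice. We first construct an $\aleph_1$-complete Souslin tree from a family of non reflecting sets with few initial segments (Theorem 2 below). It follows that, in the absence of such trees, every family of clubs with few initial segments is diagonalized by one club (Theorem 3 below). This already rules out all $\kappa$-c.c. collapses of an inaccessible $\kappa$, however large $\kappa$ is (Corollary 4 below); for other chain condition forcings that add Souslin trees see [BR]. We then diagonalize the clubs of $L[A\cap\delta]$ for many $\delta$ at once (Theorems 5 and 7 below). This eliminates second order quantifiers over these models (Theorem 8 below) and gives the main result: **if $GCH+SH(\aleph_2)$ holds, then in $L$ the cardinal $\aleph_2^V$ is $\Pi^1_n$-indescribable for every $n$, and is a stationary limit of such cardinals** (Corollary 9 below).

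The preprint [AG] announces a model of $GCH+SH(\aleph_2)$, obtained from a weakly compact $\kappa$ by a $\kappa$-c.c. forcing. Each of Corollaries 4 and 9 is incompatible with that announcement. We have not tried to locate the faulty step in its proof. The present paper proves lower bounds only.

Several ideas are borrowed. The $\omega$ successive attempts in Theorem 2 come from the proof of Theorem 3 in [KjSh]. What we add is that the ladders avoid a whole family of sets, and that the set to be avoided is handed down the recursion. The sets $N(C,i)$ of Theorem 3 are a form of Rinot's device of moving the non-accumulation points of a club in $\aleph_1$ ways ([R1], [R2]). Theorem 5 is a fragment of Jensen's proof of $\square$ ([J]), arranged in the manner of Silver and of Friedman and Koepke [FK]. We prove it because we need it relative to a predicate.

**1. Notation:** (1) Throughout, $\kappa=\aleph_2$ and $E_i=\{\alpha<\kappa:\operatorname{cf}\alpha=\aleph_i\}$ for $i<2$. For $0<\beta<\kappa$ fix a surjection $e_\beta:\omega_1\to\beta$.

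(2) $\operatorname{acc}X$ is the set of $\gamma$ with $0<\gamma<\kappa$ and $\sup(X\cap\gamma)=\gamma$. A set is *closed* if it contains all its accumulation points below its supremum. $X$ is *almost contained in $C$ below $\delta$* if $(X\cap\delta)\setminus C$ is bounded in $\delta$.

(3) A set $N\subseteq\kappa$, stationary or not, is *non reflecting* if $N\cap\delta$ is non-stationary in $\delta$ for every $\delta\in E_1$. A family $\mathcal N$ of subsets of $\kappa$ is *narrow* if $|\{N\cap\alpha:N\in\mathcal N\}|\le\aleph_1$ for every $\alpha<\kappa$.

(4) Our trees are downward closed subsets of $2^{<\kappa}$. We write $\operatorname{ht}x$ for the length of $x$, $T_\alpha$ for the nodes of height $\alpha$, and $T(\alpha)$ for the nodes of height less than $\alpha$. A tree is *$\aleph_1$-complete* if every countable chain has an upper bound.

(5) By (H) we mean: $2^{\aleph_0}=\aleph_1$, $2^{\aleph_1}=\aleph_2$, and there is no $\aleph_1$-complete $\aleph_2$-Souslin tree. By [G], 2.1, the two equations imply $\diamondsuit(S)$ for every stationary $S\subseteq E_0$.

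**2. Theorem** Suppose that

(a) $2^{\aleph_0}=\aleph_1$, $S\subseteq E_0$ is stationary and $\diamondsuit(S)$ holds;

(b) $\mathcal N$ is a narrow family of non reflecting subsets of $\kappa$;

(c) for every stationary $X\subseteq S$ there are $N\in\mathcal N$ and $\delta\in E_1$ with $\sup(N\cap X\cap\delta)=\delta$.

*Then* there is an $\aleph_1$-complete Souslin tree on $\aleph_2$.

**Discussion** When $\mathcal N=\{S\}$ this is the theorem of [KjSh] for $\aleph_2$. In our applications no member of $\mathcal N$ is stationary. Narrowness lets us choose one ladder at each $\delta\in E_1$ whose limit points avoid a final segment of every member of $\mathcal N$. Descending along the ladders towards a point of $N$, we then reach it from above, with an interval below it in which an antichain can be met.

**Proof** Let $\mathcal J$ consist of all subsets of countable unions of members of $\mathcal N$. For $\alpha\in E_0$ fix an increasing cofinal sequence $\langle c_\alpha(k):k<\omega\rangle$.

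Let $\alpha\in E_1$. List the sets $N\cap\alpha$, $N\in\mathcal N$, in type $\omega_1$, allowing repetitions, and let $N^\alpha_\xi$ be the union of those with index at most $\xi$. The sets $N^\alpha_\xi$ increase with $\xi$, belong to $\mathcal J$ and are non-stationary in $\alpha$. For $N\in\mathcal J$ let $\eta(\alpha,N)$ be the least $\eta<\omega_1$ with $N\cap\alpha\subseteq N^\alpha_\eta$. By a diagonal intersection, choose an increasing continuous cofinal sequence $\langle c_\alpha(\xi):\xi<\omega_1\rangle$ in $\alpha$, with $c_\alpha(0)=0$, such that $c_\alpha(\lambda)\notin N^\alpha_\xi$ whenever $\lambda$ is a limit ordinal and $\xi<\lambda$. This gives:

$(*)$ If $N\in\mathcal J$, $\eta=\eta(\alpha,N)$ and $\beta\in N\cap\alpha$ is above $c_\alpha(\eta+1)$, then for some $\xi$ we have $c_\alpha(\xi)<\beta\le c_\alpha(\xi+1)$ and $\beta\in N^\alpha_\xi$.

By $\diamondsuit(S)$ and the usual coding, fix sets $Z^n_\alpha$ ($n<\omega$, $\alpha\in S$) with the following property. If each $A^n\subseteq 2^{<\kappa}$ has at most $\aleph_1$ members of each height, then for stationarily many $\alpha\in S$ we have $Z^n_\alpha=A^n\cap2^{<\alpha}$ for all $n$.

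Given $n<\omega$ and a set $S_n\subseteq S$, we build a tree $T=T^n$ by induction on levels. Along with it we define nodes $y(\alpha,N,x)$ for $N\in\mathcal J$ and $x\in T$. If $\operatorname{ht}x\ge\alpha$ then $y(\alpha,N,x)=x$. Otherwise $y(\alpha,N,x)$ will be an extension of $x$ in $T_\alpha$. Let $T_0=\{\emptyset\}$. For $\alpha>0$ and $x\in T(\alpha)$ there are four cases.

(i) $\alpha=\alpha'+1$. Give each node of $T_{\alpha'}$ both immediate successors, and let $y(\alpha,N,x)=y(\alpha',N,x)^\frown\langle0\rangle$.

(ii) $\alpha\in S_n$. Let $T_\alpha$ consist of the unions of all cofinal branches of $T(\alpha)$. Let $y(\alpha,N,x)$ be an extension of $x$ in $T_\alpha$. If $Z^n_\alpha$ is a maximal antichain of $T(\alpha)$, choose this extension above a member of $Z^n_\alpha$.

(iii) $\alpha\in E_0\setminus S_n$. Define $T_\alpha$ as in (ii). Let $x_0=x$, $x_{k+1}=y(c_\alpha(k),N,x_k)$ and $y(\alpha,N,x)=\bigcup_kx_k$.

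(iv) $\alpha\in E_1$. Let $x_0=x$ and $x_{\xi+1}=y(c_\alpha(\xi+1),N^\alpha_\xi,x_\xi)$, and take unions at limit $\xi<\omega_1$. By (ii) and (iii) every $x_\xi$ is a node, and its height is $\max\{\operatorname{ht}x,c_\alpha(\xi)\}$. Put $b_\alpha(x)=\bigcup_{\xi<\omega_1}x_\xi$ and
$$T_\alpha=\{b_\alpha(x):x\in T(\alpha)\},\qquad y(\alpha,N,x)=b_\alpha\big(y(c_\alpha(\eta(\alpha,N)+1),N,x)\big).$$

Every node has extensions at all higher levels, so the choice in (ii) is possible. By $CH$ all levels have size at most $\aleph_1$. The tree is $\aleph_1$-complete and every node splits, so it is Souslin if it has no antichain of size $\aleph_2$. We write $y^n$ and $b^n_\alpha$ for the functions belonging to $T^n$.

Suppose that the conclusion of the theorem fails. By induction on $n$, put $S_n=S\cap\bigcap_{k<n}X_k$, build $T^n$ from $S_n$, choose a maximal antichain $A^n\subseteq T^n$ of size $\aleph_2$, and let
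$$X_n=\{\alpha\in S: Z^n_\alpha=A^n\cap T^n(\alpha)\text{ and this is a maximal antichain of }T^n(\alpha)\}.$$
The set $X=\bigcap_nX_n$ is stationary. A member of $X$ belongs to every $S_n$, and any other ordinal belongs to only finitely many $S_n$.

**2.1 Claim** Let $N\in\mathcal J$, $\beta\in N\cap X$ and $\beta\le\alpha<\kappa$. Then for all large enough $n$, and for every $x\in T^n(\beta)$, the node $y^n(\alpha,N,x)$ extends a member of $A^n$.

**Proof** We use induction on $\alpha$, for all $N$ together. If $\alpha\in X$, then (ii) gives the conclusion for every $n$.

Assume $\alpha\notin X$. Then $\beta<\alpha$, and for large $n$ the level $\alpha$ of $T^n$ is built by (i), (iii) or (iv). It suffices to find $\alpha'$ and $N'\in\mathcal J$, independent of $n$ and $x$, such that $\beta\le\alpha'<\alpha$, $\beta\in N'$, and for large $n$ the node $y^n(\alpha,N,x)$ extends $y^n(\alpha',N',x')$ for some $x'\in T^n(\beta)$.

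In case (i) take the predecessor of $\alpha$ and $N'=N$. In case (iii) take the least $c_\alpha(k)\ge\beta$ and $N'=N$; here $x'=x_k$. In case (iv) let $\eta=\eta(\alpha,N)$. If $\beta\le c_\alpha(\eta+1)$, take $\alpha'=c_\alpha(\eta+1)$, $N'=N$ and $x'=x$. Otherwise take $\xi$ from $(*)$, and let $\alpha'=c_\alpha(\xi+1)$ and $N'=N^\alpha_\xi$. Now $x'$ is the $\xi$-th node in the construction of $b^n_\alpha(y^n(c_\alpha(\eta+1),N,x))$. Its height is the maximum of $\operatorname{ht}x$, $c_\alpha(\eta+1)$ and $c_\alpha(\xi)$, which is less than $\beta$. $\dashv$ 2.1

Apply (c) to $X$ to get $N$ and $\delta$. For each $n$ choose $a_n\in A^n$ of height above $\delta$, and write $a_n\restriction\delta=b^n_\delta(x^n)$ with $x^n\in T^n(\delta)$. As $\operatorname{cf}\delta=\aleph_1$, there is $\beta\in N\cap X\cap\delta$ above $c_\delta(\eta(\delta,N)+1)$ and above the heights of all the $x^n$. Take $\xi$ from $(*)$. For every $n$, the node $b^n_\delta(x^n)$ extends $y^n(c_\delta(\xi+1),N^\delta_\xi,x')$ for some $x'\in T^n(\beta)$. By 2.1, for large $n$ it extends a member of $A^n$. That member lies strictly below $a_n$, which is impossible in an antichain. $\dashv$ 2

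We now obtain non reflecting sets from closed sets, by taking at most one point from each gap. For a closed $C\subseteq\kappa$ and $i<\omega_1$ let
$$N(C,i)=\{e_\beta(i):0<\beta\in C\text{ and }e_\beta(i)>\sup(C\cap\beta)\}.$$
These sets are disjoint from $C$. Every $\xi\notin C$ with $0<\xi<\sup C$ belongs to one of them, as is seen by taking $\beta=\min(C\setminus\xi)$.

**3. Theorem** Assume (H), and let $\mathcal C$ be a narrow family of closed subsets of $\kappa$. Then there is a stationary $X\subseteq E_0$ such that $X\cap N(C,i)\cap\delta$ is bounded in $\delta$ for all $C\in\mathcal C$, $i<\omega_1$ and $\delta\in E_1\cup\{\kappa\}$. In particular, the club $\operatorname{acc}X$ is almost contained below $\kappa$ in every member of $\mathcal C$ which is a club of $\kappa$.

**Proof** Let $\mathcal N=\{N(C,i):C\in\mathcal C,\ i<\omega_1\}$. The set $N(C,i)\cap\alpha$ consists of $N(C\cap\alpha,i)$ and at most one more point. Hence $\mathcal N$ is narrow. Let $\delta\in E_1$. If $C\cap\delta$ is bounded in $\delta$, then so is $N(C,i)\cap\delta$. If not, $C\cap\delta$ is a club of $\delta$ disjoint from $N(C,i)$. So the members of $\mathcal N$ are non reflecting.

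By (H), clause (c) of Theorem 2 fails for $S=E_0$. This gives $X$ as required for all $\delta\in E_1$. It works for $\delta=\kappa$ too, since an unbounded subset of $\kappa$ is unbounded in some $\delta\in E_1$. If $C\in\mathcal C$ is a club of $\kappa$, then $X\setminus C$ is the union of $\aleph_1$ bounded sets. So $X\setminus C$ is bounded, and hence so is $\operatorname{acc}X\setminus C$. $\dashv$ 3

**4. Corollary** Suppose that $\kappa=\aleph_2^V$ is strongly inaccessible in $W$, and that $V$ is a $\kappa$-c.c. generic extension of $W$ satisfying $2^{\aleph_0}=\aleph_1$ and $2^{\aleph_1}=\aleph_2$. Then in $V$ there is an $\aleph_1$-complete Souslin tree on $\aleph_2$.

**Proof** The clubs of $\kappa$ which belong to $W$ form a narrow family. If (H) held, Theorem 3 would give a club $D$ almost contained in all of them. By the chain condition $D$ contains a club $C\in W$. But then $D$ is not almost contained in $\operatorname{acc}C\in W$. $\dashv$ 4

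To use Theorem 3 at an ordinal $\delta<\kappa$, we need an inner model in which $\delta$ is regular, so that $\omega_1$ bounded subsets of $\delta$ have a bounded union. The next theorem, which is proved in $ZFC$, will supply such ordinals.

**5. Theorem** For every $B\subseteq\kappa$ there is a stationary $S\subseteq E_0$ with the following property. If $\delta\in E_1$, $\delta>\omega_1$ and $S\cap\delta$ is stationary in $\delta$, then $\delta$ is regular in $L[B\cap\delta]$.

**Proof** We use these standard facts about the structures $J^P_\alpha=(J^P_\alpha,\in,P\cap J^P_\alpha)$; see [SZ], §1.

(J1) The $J^P_\alpha$ form a continuous increasing hierarchy of transitive sets, each a member of the later ones. $J^P_\alpha$ has ordinal height $\omega\alpha$ and contains its finite subsets. There is a uniformly $\Sigma_1$ well ordering of which each $J^P_\alpha$ is an initial segment.

(J2) There are uniformly $\Sigma_1$ Skolem functions $h_\alpha(n,y)$ for $\Sigma_1$ formulas. They increase with $\alpha$ and are continuous at limits. The least $\Sigma_1$-elementary substructure containing $Y$ consists of the values $h_\alpha(n,y)$, for $n<\omega$ and finite sequences $y$ from $Y$.

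(J3) If $H\prec_{\Sigma_1}J^P_\alpha$, then the transitive collapse $\pi$ maps $H$ onto some $J^{\bar P}_{\bar\alpha}$, where $\bar\alpha\le\alpha$ and $\bar P=\pi[P\cap H]$.

(J4) $J^P_{\alpha+1}$ satisfies $\Sigma_0$-separation and is the union of an increasing $\omega$-sequence of its elements. The subsets of $J^P_\alpha$ which belong to it are those definable over $J^P_\alpha$ with parameters.

For $\omega_1\le\gamma<\kappa$ let
$$P^\gamma=(B\cap\gamma)\cup\{\langle\beta,i,e_\beta(i)\rangle:0<\beta<\gamma,\ i<\omega_1\},$$
and write $J^\gamma_\alpha$ for $J^{P^\gamma}_\alpha$. List the existential formulas $\exists z\,\varphi_j(z,\bar v)$, $j<\omega$, so that the existential subformulas of $\varphi_j$ occur before the $j$-th place. In any $J^\gamma_\alpha$, let $f_j(y)$ be the least $z$ with $\varphi_j(z,y)$, if $y$ is a sequence of the right length and there is such a $z$. Otherwise let $f_j(y)=\emptyset$.

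A *location over $\gamma$* is a pair $s=(\alpha,I)$, where $\alpha\ge\omega_1$ and $I$ is an initial segment of $\omega\times J^\gamma_\alpha$ in the lexicographic order. We allow $I$ to be empty or the whole set. Locations are well ordered, first by $\alpha$ and then by inclusion of $I$. For $Y\subseteq J^\gamma_\alpha$, let $H_s(Y)$ be the least $\Sigma_1$-elementary substructure of $J^\gamma_\alpha$ which includes $Y$ and which contains $f_j(y)$ whenever it contains $y$ and $(j,y)\in I$.

**5.1 Fact** Let $s=(\alpha,I)$ be a location over $\gamma$, let $H=H_s(\omega_1\cup\{p\})$, and let $\pi$ be the collapse of $H$. Then $\bar\gamma=H\cap\gamma$ is an ordinal, and $\pi$ maps $H$ onto some $J^{\bar\gamma}_{\bar\alpha}$. For an initial segment $I'$ of $I$ let $\bar I'=\{(j,\pi(y)):(j,y)\in I',\ y\in H\}$. Then $(\bar\alpha,\bar I')$ is a location over $\bar\gamma$, and
$$\pi[H_{(\alpha,I')}(Y)]=H_{(\bar\alpha,\bar I')}(\pi[Y])\quad\text{for all }Y\subseteq H.$$

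Indeed, $H$ includes $\omega_1$ and contains $e_\beta(i)$ along with each nonzero $\beta<\gamma$. So $H\cap\gamma$ is an ordinal and $\pi[P^\gamma\cap H]=P^{\bar\gamma}$, and (J3) applies. If $(j,y)\in I$, then $H$ is closed under all $f_{j'}$ with $j'<j$. By the Tarski–Vaught argument, $\varphi_j$ is absolute between $H$ and $J^\gamma_\alpha$. Hence, if also $y\in H$, then $\pi$ commutes with $f_j$ at $y$. It commutes with the $\Sigma_1$ Skolem function as well, and the equation follows. $\dashv$ 5.1

We write $\bar s$ for $(\bar\alpha,\bar I)$. Say that $s$ *collapses* $\gamma$ if $\gamma\subseteq H_s(\omega_1\cup\{p\})$ for some $p$. By 5.1 it is enough for this hull to be cofinal in $\gamma$. If some location collapses $\gamma$, let $s(\gamma)=(\alpha,I)$ be the least one.

Apply 5.1 to a hull at $s=s(\gamma)$ which includes $\gamma$. Then $\bar s$ also collapses $\gamma$. Moreover $\bar s\le s$, since $\bar\alpha\le\alpha$, and if $\bar\alpha=\alpha$ then $\pi(y)\le y$ for all $y$ in the hull. So $\bar s=s$, and some $p$ satisfies $H_{s(\gamma)}(\omega_1\cup\{p\})=J^\gamma_\alpha$. Let $p(\gamma)$ be the least such $p$.

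Define $g:E_0\to\omega_1$ as follows. If $s(\gamma)$ is defined, then $g(\gamma)$ is the least $i<\omega_1$ such that $H_{s(\gamma)}(i\cup\{p(\gamma)\})\cap\gamma$ is cofinal in $\gamma$. There is such an $i$ because $\operatorname{cf}\gamma=\omega$. Otherwise $g(\gamma)=0$. Choose $i^*$ for which $S=g^{-1}\{i^*\}$ is stationary.

Fix $\delta\in E_1$ above $\omega_1$ which is singular in $L[B\cap\delta]$. We must show that $S\cap\delta$ is non-stationary. In $L[P^\delta]$ there is a cofinal map from $\omega_1$ into $\delta$. So $s=s(\delta)=(\alpha,I)$ and $p=p(\delta)$ are defined.

**5.2 Claim** $I$ has no largest element, and if $I=\emptyset$ then $\alpha$ is a limit ordinal.

**Proof** If $(j,y)$ were the largest element of $I$, we could delete it and still collapse $\delta$, using the parameter $\langle p,f_j(y)\rangle$. This contradicts the minimality of $s$.

Suppose $I=\emptyset$ and $\alpha=\alpha'+1$. As $\operatorname{cf}\delta>\omega$, we have $\delta\le\omega\alpha'$. By (J2), some partial map from $\omega\times\omega_1^{<\omega}$ onto $\delta$ is $\Sigma_1$-definable over $J^\delta_{\alpha'+1}$ with parameters. By (J4) it is the union of countably many maps definable over $J^\delta_{\alpha'}$. One of these, defined from $q$ say, has range cofinal in $\delta$. Then the smaller location $(\alpha',\omega\times J^\delta_{\alpha'})$ collapses $\delta$ with the parameter $q$, a contradiction. $\dashv$ 5.2

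If $I\ne\emptyset$, let $\Lambda$ be the set of locations $(\alpha,I')$ with $I'\subsetneq I$. If $I=\emptyset$, let $\Lambda$ be the set of locations $(\alpha',\emptyset)$ with $\alpha'<\alpha$ and $p\in J^\delta_{\alpha'}$. For $t\in\Lambda$ put $H_t=H_t(\omega_1\cup\{p\})$ and $\gamma_t=H_t\cap\delta$.

By 5.2 and (J2), the sets $H_t$ form an increasing continuous chain with union $J^\delta_\alpha$. By the minimality of $s$, each $\gamma_t$ is less than $\delta$. So the accumulation points of $\{\gamma_t:t\in\Lambda\}$ below $\delta$ form a club $C$ of $\delta$.

Let $\gamma\in C$, and let $t$ be least with $\gamma_t\ge\gamma$. Then $t$ is a limit in $\Lambda$, so $H_t=\bigcup_{t'<t}H_{t'}$ and $\gamma_t=\gamma$. Apply 5.1 to $H_t$, obtaining a collapse $\pi$ and a location $\bar t=(\bar\alpha,\bar I)$ over $\gamma$.

**5.3 Claim** $s(\gamma)=\bar t$ and $p(\gamma)=\pi(p)$.

**Proof** We have $H_{\bar t}(\omega_1\cup\{\pi(p)\})=J^\gamma_{\bar\alpha}$, so $\bar t$ collapses $\gamma$. Suppose that a smaller location $u=(\alpha^*,I^*)$ collapses $\gamma$ with the parameter $\pi(q)$. We find $t'<t$ in $\Lambda$ such that
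$$H_u(\omega_1\cup\{\pi(q)\})\subseteq\pi[H_{t'}].$$
This gives $\gamma\subseteq H_{t'}$, contrary to $\gamma_{t'}<\gamma$.

If $\alpha^*<\bar\alpha$, let $J=\pi^{-1}(J^\gamma_{\alpha^*})$, and take $t'<t$ with $q,J\in H_{t'}$. Formulas relativized to $J$ are $\Sigma_0$, so both $H_{t'}\cap J$ and $H_t\cap J$ are fully elementary in $(J,\in,P^\delta\cap J)$. Hence $\pi[H_{t'}\cap J]$ is an elementary substructure of $J^\gamma_{\alpha^*}$. It includes $\omega_1\cup\{\pi(q)\}$, and therefore includes the hull at $u$.

If $\alpha^*=\bar\alpha$, then $I^*\subsetneq\bar I$. So $I\neq\emptyset$, and we may write $t=(\alpha,I_t)$. Pick $(j,y)\in I_t$ with $y\in H_t$ and $(j,\pi(y))\notin I^*$. Take $t'=(\alpha,I')<t$ with $(j,y)\in I'$ and $q\in H_{t'}$. Then $I^*\subseteq\bar I'$, and 5.1 gives the inclusion.

Thus $s(\gamma)=\bar t$. Finally, suppose that $\pi(q)<\pi(p)$ and $H_{\bar t}(\omega_1\cup\{\pi(q)\})=J^\gamma_{\bar\alpha}$. Then
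$$p\in H_t(\omega_1\cup\{q\})\subseteq H_s(\omega_1\cup\{q\}).$$
So the last hull is all of $J^\delta_\alpha$. As $q<p$, this contradicts the choice of $p$. $\dashv$ 5.3

The countable set $H_s(i^*\cup\{p\})\cap\delta$ has a bound $\rho<\delta$. For $\gamma\in C\cap E_0$, 5.1 and 5.3 give
$$H_{s(\gamma)}(i^*\cup\{p(\gamma)\})\cap\gamma\subseteq H_s(i^*\cup\{p\})\cap\delta.$$
So $g(\gamma)>i^*$ if $\gamma>\rho$. Hence a final segment of $C$ is disjoint from $S$. $\dashv$ 5

**6. Definition** Let $A,B\subseteq\kappa$.

(1) An ordinal $\delta\in E_1\cup\{\kappa\}$ is *$A$-regular* if $\delta>\omega_1$ and $\delta$ is regular in $L[A\cap\delta]$. Note that $\kappa$ is $A$-regular, and that $A$-regular ordinals are closed under Gödel's pairing function.

(2) $B$ *codes* $A$ if there is a $\Sigma_1$ formula which, for every $B$-regular $\delta$, defines $A\cap\delta$ in $L[B\cap\delta]$ from the parameters $\delta$ and $B\cap\delta$. In that case every $B$-regular ordinal is $A$-regular. Coding is transitive, and by pairing any countably many sets are coded by a single set.

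(3) Let $\gamma\le\kappa$ be infinite. An *$A$-model at $\gamma$* is a structure
$$M=(L_\eta[A\cap\gamma],\in,\gamma,A\cap\gamma,Z_1,\dots,Z_k)$$
which satisfies $ZF^-$ ($ZF$ without Power Set, with Collection). Here $\gamma$, $A\cap\gamma$ and the sets $Z_l\subseteq\gamma$ are distinguished elements. For $\beta\le\gamma$, let $M[\beta]\prec M$ be the set of elements definable from ordinals below $\beta$. Put $C(M)=\{\beta<\gamma:M[\beta]\cap\gamma=\beta\}$.

We record the usual consequences of regularity and condensation.

**6.1 Fact** Let $\delta$ be $A$-regular and let $M$ be an $A$-model at $\delta$. Then $C(M)$ is a club of $\delta$ and belongs to $L[A\cap\delta]$. For $\gamma\in C(M)$, the transitive collapse of $M[\gamma]$ is an $A$-model $\bar M$ at $\gamma$ with distinguished sets $Z_l\cap\gamma$, and $C(M)\cap\gamma=C(\bar M)\in L[A\cap\gamma]$.

**7. Theorem** Assume (H), and let $A\subseteq\kappa$.

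(1) The $A$-regular members of $E_1$ form a stationary set.

(2) There are a club $F\subseteq\kappa$ and a set $B$ coding $A$ and $F$ such that, for every $B$-regular $\delta$, the club $F$ is almost contained below $\delta$ in every club of $\delta$ which belongs to $L[A\cap\delta]$.

**Proof** (1) Let $S$ be given by Theorem 5 for $A$, and let $D$ be a club of ordinals above $\omega_1$. If $S\cap D$ were non reflecting, Theorem 2 would apply to this stationary set with $\mathcal N=\{S\cap D\}$, contrary to (H). So $S\cap D\cap\delta$ is stationary in some $\delta\in E_1$. This $\delta$ is in $D$ and is $A$-regular.

(2) Let $\mathcal C$ consist of all sets $C(M)$, where $M$ is an $A$-model at an $A$-regular ordinal. We check that $\mathcal C$ is narrow.

Let $\alpha<\kappa$ be infinite and let $C=C(M)$ be a club of $\delta$. If $\delta\le\alpha$, then $C\in L[A\cap\delta]\subseteq L[A\cap\alpha]$. If $\delta>\alpha$ and $C\cap\alpha\neq\emptyset$, then $\gamma=\sup(C\cap\alpha)$ is in $C$, and $C\cap\alpha$ differs from $C\cap\gamma$ by at most one point. By 6.1, in all cases $C\cap\alpha\in L[A\cap\alpha]$. By (1), some ordinal between $\alpha$ and $\kappa$ is a cardinal of $L[A\cap\alpha]$. Since this model satisfies $2^{|\alpha|}=|\alpha|^+$, it contains at most $\aleph_1$ subsets of $\alpha$.

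Take $X$ from Theorem 3 and let $F=\operatorname{acc}X$. Let $B$ code $A$, $X$, $F$ and, through pairing, the sequence $\langle e_\beta:0<\beta<\kappa\rangle$.

Let $\delta$ be $B$-regular and let $C_0\in L[A\cap\delta]$ be a club of $\delta$. Choose an $A$-model $M$ at $\delta$ with distinguished set $C_0$. Then $C=C(M)\subseteq C_0$. The sequence $\langle X\cap N(C,i):i<\omega_1\rangle$ belongs to $L[B\cap\delta]$, and each of its terms is a bounded subset of $\delta$. In that model $\delta$ is regular, and $\delta>\omega_1$. So the union of the sequence is bounded in $\delta$. This union is $(X\cap\delta)\setminus C$. Thus $X$, and hence $F$, is almost contained in $C_0$ below $\delta$. $\dashv$ 7

For a set $A\subseteq\kappa$ and an $A$-regular $\delta$, let
$$\mathfrak P^A_\delta=(\mathcal P(\delta)\cap L[A\cap\delta],\ \in,\ G,\ A\cap\delta),$$
where $G$ is the graph of the pairing function on $\delta$ and $A\cap\delta$ is a distinguished element. The first order theory of this structure contains the second order theory of $(\delta,<,A\cap\delta)$ as computed in $L[A\cap\delta]$.

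**8. Theorem** Assume (H). For every $A\subseteq\kappa$ there are stationarily many $A$-regular $\delta\in E_1$ such that $\mathfrak P^A_\delta$ and $\mathfrak P^A_\kappa$ are elementarily equivalent.

**Proof** A *representation* of a formula $\varphi(v_1,\dots,v_k)$ is a triple $(B,D,\chi)$ with the following properties. The set $B$ codes $A$, $D$ is a club of $\kappa$, and $\chi$ is a $\Sigma_1$ formula. For every $B$-regular $\delta\in D\cup\{\kappa\}$ and every tuple $\bar Z$ from $\mathfrak P^A_\delta$,
$$\mathfrak P^A_\delta\models\varphi(\bar Z)\iff L[B\cap\delta]\models\chi(\delta,B\cap\delta,\bar Z).$$
We may always replace $B$ by a set $B'$ which codes it, changing $\chi$ accordingly. This is because "$L[B\cap\delta]\models\chi$" is a $\Sigma_1$ statement about $B\cap\delta$ and the other parameters.

**8.1 Lemma** Every formula has a representation.

**Proof** We use induction on formulas. For atomic formulas take $B=A$. For a conjunction, pass to a set coding both given sets and intersect the clubs. For an existential quantifier, note that "$Z\subseteq\delta$ and $Z\in L[A\cap\delta]$" is $\Sigma_1$. It remains to treat negation.

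Let $(B,D,\chi)$ represent $\varphi$. Apply Theorem 7(2) with $B$ in the place of $A$, obtaining a club $F$ and a set $B'$ which codes $B$ and $F$. Let $D'=D\cap\operatorname{acc}F$. Fix a $B'$-regular $\delta\in D'\cup\{\kappa\}$ and a tuple $\bar Z$ from $\mathfrak P^A_\delta$.

For infinite $\gamma\le\delta$, consider the $B$-models at $\gamma$ with distinguished sets $Z_l\cap\gamma$ in which $\chi$ holds of the distinguished elements. If there is one, let $M_\gamma$ be the one of least height. Let $t_\gamma$ be the theory of $M_\gamma$ with constants for all ordinals below $\gamma$. Thus $\varphi(\bar Z)$ holds in $\mathfrak P^A_\delta$ if and only if $M_\delta$ exists. We claim that this is equivalent to:

$(**)$ There is $\rho<\delta$ such that $M_\gamma$ exists for every $\gamma\in F\cap(\rho,\delta)$, and $t_\gamma\subseteq t_{\gamma'}$ whenever $\gamma<\gamma'$ are in $F\cap(\rho,\delta)$.

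Suppose first that $M_\delta$ exists. The minimality of its height is a first order property of $M_\delta$. So for $\gamma\in C(M_\delta)$, the collapse of $M_\delta[\gamma]$ is $M_\gamma$, and $t_\gamma$ is the restriction of $t_\delta$ to the constants below $\gamma$. By the choice of $F$, a final segment of $F\cap\delta$ lies in $C(M_\delta)$. Hence $(**)$ holds.

Conversely, assume $(**)$. For $\gamma<\gamma'$ in $F\cap(\rho,\delta)$, send each element of $M_\gamma[\gamma]$ to the element of $M_{\gamma'}[\gamma']$ with the same definition. As $t_\gamma\subseteq t_{\gamma'}$, this gives a commuting system of elementary embeddings. The set $F\cap\delta$ is cofinal in $\delta$ and $\operatorname{cf}\delta>\omega$, so the direct limit is well founded.

The embeddings fix the ordinals below $\gamma$, and these are exactly the members of the first distinguished element of $M_\gamma[\gamma]$. Therefore the distinguished elements of the transitive collapse of the limit are $\delta$, $B\cap\delta$ and $\bar Z$. This collapse satisfies $ZF^-$, $V=L[B\cap\delta]$ and $\chi$. It is thus a $B$-model at $\delta$ of the required kind, and $M_\delta$ exists. The equivalence is proved.

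Now let $\gamma<\delta$ and suppose that $M_\gamma$ exists. By minimality and condensation, its height is less than $(\gamma^+)^{L[B\cap\gamma]}$, which is at most $\delta$. So in $(**)$ we may confine all the searches for models to heights below $\delta$. In that form $(**)$ is absolute for transitive models of $ZF^-$ containing $\delta$, $B\cap\delta$, $F\cap\delta$ and $\bar Z$.

Consequently $\neg\varphi(\bar Z)$ holds in $\mathfrak P^A_\delta$ if and only if $L[B'\cap\delta]$ contains such a transitive model in which this form of $(**)$ fails. Since $B'$ codes $B$ and $F$, this is expressed by one $\Sigma_1$ formula $\chi'(\delta,B'\cap\delta,\bar Z)$, independent of $\delta$ and $\bar Z$. So $(B',D',\chi')$ represents $\neg\varphi$. $\dashv$ 8.1

Let $\sigma$ be a sentence true in $\mathfrak P^A_\kappa$, with representation $(B_\sigma,D_\sigma,\chi_\sigma)$. Choose a $B_\sigma$-model $M^\sigma$ at $\kappa$ satisfying $\chi_\sigma(\kappa,B_\sigma)$. By 6.1, for every $\delta\in C(M^\sigma)$ the formula $\chi_\sigma(\delta,B_\sigma\cap\delta)$ holds in a level of $L[B_\sigma\cap\delta]$. Being $\Sigma_1$, it holds in $L[B_\sigma\cap\delta]$. Hence $\sigma$ is true in $\mathfrak P^A_\delta$ for every $B_\sigma$-regular $\delta\in D_\sigma\cap C(M^\sigma)$.

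Let $B^*$ code all the countably many sets $B_\sigma$. By Theorem 7(1), stationarily many $B^*$-regular $\delta\in E_1$ belong to all the clubs $D_\sigma\cap C(M^\sigma)$. Each such $\delta$ is as required. $\dashv$ 8

Recall that an inaccessible $\lambda$ is *$\Pi^1_n$-indescribable* if, for every $R\subseteq V_\lambda$, every $\Pi^1_n$ sentence true in $(V_\lambda,\in,R)$ is true in $(V_\delta,\in,R\cap V_\delta)$ for some $\delta<\lambda$. The $\Pi^1_1$-indescribable cardinals are the weakly compact ones. For each $n$, the $\Pi^1_n$-indescribability of $\lambda$ is expressed by a second order sentence over $V_\lambda$ ([Ka], §6).

**9. Corollary** Suppose that $2^{\aleph_0}=\aleph_1$, $2^{\aleph_1}=\aleph_2$ and there is no $\aleph_1$-complete Souslin tree on $\aleph_2$. Then in $L$ the cardinal $\kappa=\aleph_2^V$ is $\Pi^1_n$-indescribable for every $n$, and so are stationarily many cardinals below it.

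In particular, $ZFC+GCH+SH(\aleph_2)$ proves the consistency of $ZFC+$ "there is a cardinal which is $\Pi^1_n$-indescribable for every $n$". Its consistency strength is therefore strictly greater than that of a weakly compact cardinal.

**Proof** By Theorem 7(1), $\kappa$ is a limit of cardinals of $L$. So it is inaccessible in $L$, and $V_\kappa^L=L_\kappa$.

Let $R\subseteq L_\kappa$ be in $L$, and fix a bijection $j:\kappa\to L_\kappa$ in $L$. Let $A\in L$ be a subset of $\kappa$ which codes, through pairing, the preimages of $\in$ and $R$ under $j$. Then $L[A\cap\delta]=L$ for every $\delta\le\kappa$. For a club of $\delta<\kappa$ we have $j[\delta]=L_\delta=V^L_\delta$.

For $A$-regular $\delta$ in this club, and for $\delta=\kappa$, one and the same translation turns second order sentences about $(L_\delta,\in,R\cap L_\delta)$, evaluated in $L$, into first order sentences about $\mathfrak P^A_\delta$. By Theorem 8 there are thus stationarily many $\delta$ for which, in $L$, the structures $(V_\delta,\in,R\cap V_\delta)$ and $(V_\kappa,\in,R)$ satisfy the same second order sentences.

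As $R$ was arbitrary, $\kappa$ is $\Pi^1_n$-indescribable in $L$ for every $n$. This is expressed by second order sentences, so the ordinals $\delta$ just found have the same property. Finally, $L_\kappa$ is a set model of $ZFC$ containing such cardinals, and the last assertion follows from Gödel's second incompleteness theorem. $\dashv$ 9

**10. Remark** The assumption $2^{\aleph_1}=\aleph_2$ cannot be dropped from Corollary 4 or Corollary 9. The model of $CH+SH(\aleph_2)$ in [LvSh] is a $\kappa$-c.c. extension, and it may be built over $L$ from the least weakly compact cardinal $\kappa$.

**11. Problem** (1) Does (H) imply that $\aleph_2$ is $\Pi^2_1$-indescribable in $L$? Does it imply that $0^\#$ exists?

(2) Does Corollary 9 hold for $\mu$-complete Souslin trees on $\mu^+$, for every uncountable $\mu=\mu^{<\mu}$ with $2^\mu=\mu^+$? The proof of Theorem 2 uses that a union of fewer than $\mu$ non reflecting sets is non reflecting, and this is special to $\mu=\aleph_1$.

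(3) Kojman and Shelah asked whether $GCH$ and two stationary subsets of $E_0$ which do not reflect simultaneously yield an $\aleph_2$-Souslin tree. Corollary 9 exceeds the lower bound that a positive answer would give, but does not decide the question. Do two such sets yield a family as in Theorem 2?
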